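\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{examp}{Example}

\newcommand{\ee}{\varepsilon}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\con}{{}^\smallfrown}
\newcommand{\Sig}{\boldsymbol{\Sigma}^1_2}
\newcommand{\Pii}{\boldsymbol{\Pi}^1_2}
\newcommand{\Del}{\boldsymbol{\Delta}^1_2}

\begin{document}

\title{On filling families over $\omega_1$ and over the Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext[1]{2020 \textit{Mathematics Subject Classification}:
03E02, 03E15, 05D10, 46B26.}

\begin{abstract}
A hereditary family $\fff$ of finite subsets of a set $X$ is
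$\ee$-filling if each finite $F\subseteq X$ includes a member of
$\fff$ of size at least $\ee|F|$. For every $\ee<1$ we construct, in
ZFC, an $\ee$-filling family over $\omega_1$ with no infinite
homogeneous set. This settles Fremlin's Problem DU for $\omega_1$.
We also extend the theorem of Dodos and Kanellopoulos on
$C$-measurable families: every Marczewski measurable $\ee$-filling
family over the Cantor set has a nonempty homogeneous set without
isolated points. Together, the two results show that all $\Sig$
filling families over the Cantor set have infinite homogeneous sets
if and only if no model $L[a]$, with $a$ a real, contains all the reals.
\end{abstract}

\maketitle

%--------------------------Introduction-----------------------%

\section{Introduction}

Fix a set $X$ and a number $\ee>0$. A family
$\fff\subseteq[X]^{<\omega}$ is called \textit{$\ee$-filling over $X$}
if it is closed under taking subsets and each finite $F\subseteq X$
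has a subset $G\in\fff$ with $|G|\geq\ee|F|$. A set $A\subseteq X$ is
\textit{homogeneous} for $\fff$ if $[A]^{<\omega}\subseteq\fff$, and
$\fff$ is \textit{compact} if all its homogeneous sets are finite.
The Schreier family is compact and $1/2$-filling over $\omega$.
Problem DU of D. H. Fremlin \cite{F} asks how large a homogeneous set
a $1/2$-filling family over a given cardinal must have. Its basic
case is whether a compact $1/2$-filling family exists over $\omega_1$.

Several partial results are known. Under CH there is a $1/2$-filling
family over $\omega_1$ with no \textit{uncountable} homogeneous set
(\cite{F}, 1C). A. W. Apter and M. D\v{z}amonja \cite{AD} showed that
under $\mathrm{MA}+\neg\mathrm{CH}$ any $\aleph_1$ prescribed infinite
sets can be made non-homogeneous. Variants of the filling condition
are treated in \cite{DP,D}, and compact families over uncountable sets
satisfying other largeness conditions are constructed in
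\cite{LT,AM,BLT}. In the opposite direction, it is consistent relative
to large cardinals that no filling family over $\mathfrak{c}$ is
compact (\cite{F}, Corollary 6D). The existence of a compact filling
family over an uncountable set is recorded as open in \cite{APR,D},
and we know of no later solution, even under additional axioms. Our
main result is the following.
\bigskip

\noindent \textbf{Theorem A.} \textit{For every $0<\ee<1$ there exists
a compact $\ee$-filling family over $\omega_1$.}
\bigskip

\noindent The proof is in ZFC. It uses a coherent decomposition of the
countable ordinals of the kind found in the work of D. Velleman
\cite{V} and S. Todor\v{c}evi\'{c} \cite{T}. Two counting arguments
show that the family is filling, and an infinite homogeneous set would
produce an infinite decreasing sequence of ordinals.

The second part of the paper concerns definable families over the
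Cantor set $\ccc=2^\omega$. P. Dodos and V. Kanellopoulos (\cite{DK},
Theorem A) proved that a $C$-measurable $\ee$-filling family over
$\ccc$ has a perfect homogeneous set inside every perfect set. Their
proof uses the Galvin property, which says that membership in $\fff$
can be decided on products of perfect sets. We show that a
one-dimensional regularity property already gives large homogeneous sets.
\bigskip

\noindent \textbf{Theorem B.} \textit{Let $\fff$ be $\ee$-filling over
$\ccc$ and Marczewski measurable in $[\ccc]^{<\omega}$. Then every
perfect $P\subseteq\ccc$ includes a nonempty homogeneous set without
isolated points.}
\bigskip

\noindent Theorem A of \cite{DK} follows from Theorem B by taking a
closure (Corollary \ref{cDK}). Under the hypothesis of Theorem B a
perfect homogeneous set need not exist (Example \ref{ex}).

The work in \cite{DK} was prompted by a question of S. A. Argyros,
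J. Lopez-Abad and S. Todor\v{c}evi\'{c}, who asked whether definable
filling families over $\ccc$ must have infinite homogeneous sets.
Theorems A and B give the exact answer at the second level of the
projective hierarchy.
\bigskip

\noindent \textbf{Theorem C.} \textit{The following are equivalent.}
\begin{enumerate}
\item[(1)] \textit{For every $a\in\ccc$ we have $\ccc\not\subseteq L[a]$.}
\item[(2)] \textit{For every $\ee>0$, every $\Sig$ or $\Pii$
$\ee$-filling family over $\ccc$ has, inside every perfect set, a
nonempty homogeneous set without isolated points.}
\item[(3)] \textit{For some $0<\ee<1$, every $\Del$ $\ee$-filling
family over $\ccc$ has an infinite homogeneous set.}
\end{enumerate}
\bigskip

\noindent Thus ZFC, if consistent, does not extend the theorem of
\cite{DK} to $\Del$ families, even with ``infinite'' in place of
``perfect''. We close with an application to Banach spaces.

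%--------------------------Preliminaries-----------------------%

\section{Preliminaries}

An ordinal is identified with the set of its predecessors. A family
closed under taking subsets is called \textit{hereditary}. A hereditary
$\fff\subseteq[X]^{<\omega}$ is compact in the above sense exactly when
it is closed in $\{0,1\}^X$.

For a finite binary sequence $s$ we write $\ccc_s$ for the set of
points of $\ccc$ extending $s$. Concatenation is denoted by $s\con z$.
We fix a compatible metric on $\ccc$. The set $[\ccc]^k$ is identified
with the open subset of $\ccc^k$ formed by the lexicographically
increasing tuples, and $[\ccc]^{<\omega}$ is the topological sum of
these spaces.

By a \textit{perfect set} we mean a homeomorphic copy of $\ccc$. A
subset $S$ of a Polish space is \textit{Marczewski measurable} if every
perfect set has a perfect subset which is included in $S$ or disjoint
from $S$. This property passes to complements and to preimages under
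continuous injections. The \textit{$C$-measurable} sets form the least
$\sigma$-algebra containing the open sets and closed under the Souslin
operation. Such a set has the Baire property relative to every perfect
set, and so it is Marczewski measurable (see \cite{K}).

We use two classical theorems. The first is due to Mycielski (\cite{K},
Theorem 19.1): if $P$ is perfect and $R_k\subseteq P^k$ is meager for
each $k\geq1$, then there is a perfect $Q\subseteq P$ such that no
tuple of distinct points of $Q$ lies in any $R_k$. One consequence is
that a continuous map from a perfect set to a Polish space is constant
or injective on some perfect subset. The second is due to Mansfield and
Solovay (\cite{J}, Theorem 25.23): a $\Sigma^1_2(a)$ subset of $\ccc$
which is not included in $L[a]$ has a perfect subset.

The next lemma is not new. Systems of this kind arise from simplified
$(\omega,1)$-morasses \cite{V} and from the function $\rho$ of
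\cite{T}. We include a proof because we need the uniform bound in (D1)
and, later, the form of the recursion.

\begin{lem}\label{lD}
There are sets $D_k(\beta)\subseteq\beta+1$, for $k\in\omega$ and
$\beta<\omega_1$, with the following properties.
\begin{enumerate}
\item[(D1)] $\beta\in D_k(\beta)$ and $|D_k(\beta)|\leq k+1$.
\item[(D2)] $D_k(\beta)\subseteq D_{k+1}(\beta)$ and
$\bigcup_k D_k(\beta)=\beta+1$.
\item[(D3)] If $\alpha\in D_k(\beta)$, then
$D_k(\alpha)=D_k(\beta)\cap(\alpha+1)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use recursion on $\beta$, requiring in addition that
$k-|D_k(\beta)|\to\infty$ as $k\to\infty$. Put $D_k(0)=\{0\}$. For
$\beta>0$ choose $\beta_0\leq\beta_1\leq\dots<\beta$ such that every
$\alpha<\beta$ is at most some $\beta_n$. By the inductive hypothesis
there are integers $0<k_0<k_1<\dots$ such that
\[ |D_k(\beta_n)|\leq k-n \quad\text{and}\quad
\beta_0,\dots,\beta_n\in D_k(\beta_n) \qquad\text{whenever } k\geq k_n. \]
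Put $D_k(\beta)=\{\beta\}$ for $k<k_0$, and
$D_k(\beta)=D_k(\beta_n)\cup\{\beta\}$ for $k_n\leq k<k_{n+1}$. In the
second case $|D_k(\beta)|\leq k-n+1$. This gives (D1) and the
additional requirement. Property (D3) is inherited from the
$\beta_n$.

If $k\geq k_n$, then $\beta_n\in D_k(\beta)$, so
$D_k(\beta_n)\subseteq D_k(\beta)$ by (D3). Hence
$\bigcup_kD_k(\beta)$ includes every $\beta_n+1$, and equals $\beta+1$.
Also $D_k(\beta_n)\subseteq D_{k+1}(\beta_n)\subseteq D_{k+1}(\beta)$
for $k_n\leq k<k_{n+1}$. This proves (D2).
\end{proof}

%--------------------------omega_1-----------------------%

\section{Compact $\ee$-filling families over $\omega_1$}

Throughout this section we fix $0<\ee<1$ and sets $D_k(\beta)$ as in
Lemma \ref{lD}. Let $\delta=1-\ee$, choose $p\in\omega$ with
$2^{-p}\leq\delta$, and put $M_k=(k+1)2^{k+p+2}$ and
$N_k=M_k2^{k+p+2}$. Then
\begin{equation}\label{e1}
\sum_{k\in\omega}\frac{k+1}{M_k}\leq\frac{\delta}{2}
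\qquad\text{and}\qquad
\sum_{k\in\omega}\frac{M_k}{N_k}\leq\frac{\delta}{2}.
\end{equation}

Let $E\subseteq\omega_1$ be finite, $\alpha\in E$ and $k\in\omega$. The
\textit{$k$-root} and the \textit{$k$-block} of $\alpha$ in $E$ are
\[ r^E_k(\alpha)=\min\big(E\cap D_k(\alpha)\big),\qquad
B^E_k(\alpha)=\{\beta\in E: r^E_k(\beta)=r^E_k(\alpha)\}. \]
We omit the superscript when $E$ is clear. For each $k$, the $k$-blocks
partition $E$.

\begin{lem}\label{lroot}
Let $E\subseteq\omega_1$ be finite, $\alpha,\beta\in E$ and $k\in\omega$.
\begin{enumerate}
\item[(1)] If $\alpha\in D_k(\beta)$, then $r_k(\alpha)=r_k(\beta)$. In
particular, $r_k(r_k(\beta))=r_k(\beta)$.
\item[(2)] $r_{k+1}(\alpha)=r_{k+1}(r_k(\alpha))\leq r_k(\alpha)\leq\alpha$
and $B_k(\alpha)\subseteq B_{k+1}(\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By (D3), the set $E\cap D_k(\alpha)$ is a nonempty initial segment
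of $E\cap D_k(\beta)$.\\
(2) Since $r_k(\alpha)\in D_k(\alpha)\subseteq D_{k+1}(\alpha)$, the
equality follows from (1). The inequalities hold by (D1). The equality
shows that the $k$-root of a point determines its $(k+1)$-root, which
gives the inclusion.
\end{proof}

So, as $k$ increases, the block of a point grows and its root moves
down. We shall keep those points whose block cannot grow too many times
while the root stays fixed.

\begin{defn}\label{dF}
Let $E\subseteq\omega_1$ be finite.
\begin{enumerate}
\item[(1)] $E$ is \emph{thin} if $|B_k(\alpha)|\leq M_k$ for all
$\alpha\in E$ and $k\in\omega$.
\item[(2)] A point $\alpha\in E$ is \emph{$k$-stagnant in $E$} if there
are at least $N_k$ integers $l\geq k$ with
\[ r_{l+1}(\alpha)=r_k(\alpha)\quad\text{and}\quad
B_{l+1}(\alpha)\neq B_l(\alpha). \]
It is \emph{mobile in $E$} if it is not $k$-stagnant for any $k\in\omega$.
\end{enumerate}
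We let $\fff_\ee$ be the family of all $G$ for which there is a thin
finite set $E$ with $G\subseteq E\subseteq\omega_1$ such that every
point of $G$ is mobile in $E$. Such an $E$ is called a \emph{witness}
for $G$.
\end{defn}

Theorem A is a consequence of the following.

\begin{thm}\label{tA}
The family $\fff_\ee$ is compact and $\ee$-filling over $\omega_1$.
\end{thm}

The first two lemmas give the density estimate.

\begin{lem}\label{lthin}
Every finite $F\subseteq\omega_1$ has a thin subset $E$ with
$|E|\geq(1-\delta/2)|F|$.
\end{lem}
\begin{proof}
For $\gamma\in F$ and $k\in\omega$ put
$U_k(\gamma)=\{\beta\in F:\gamma\in D_k(\beta)\}$, and let
\[ H_k=\{\gamma\in F:|U_k(\gamma)|>M_k\}. \]
Counting pairs and using (D1), we get
\[ M_k|H_k|\leq\sum_{\gamma\in F}|U_k(\gamma)|
=\sum_{\beta\in F}|F\cap D_k(\beta)|\leq(k+1)|F|. \]
By (\ref{e1}), the set $E=F\setminus\bigcup_kH_k$ has at least
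$(1-\delta/2)|F|$ points. Let $\alpha\in E$, $k\in\omega$ and
$\gamma=r^E_k(\alpha)$. Then $B^E_k(\alpha)\subseteq U_k(\gamma)$. As
$\gamma\in E$, we have $\gamma\notin H_k$, and so
$|B^E_k(\alpha)|\leq M_k$.
\end{proof}

\begin{lem}\label{lmobile}
If $E$ is thin, then at least $(1-\delta/2)|E|$ points of $E$ are
mobile in $E$.
\end{lem}
\begin{proof}
Let $R_l=\{\gamma\in E:r_l(\gamma)=\gamma\}$. By Lemma \ref{lroot},
this is the set of all $l$-roots, and $R_{l+1}\subseteq R_l$. Call a
pair $(\gamma,l)$ a \textit{merger} if $\gamma\in R_{l+1}$ and
$B_{l+1}(\gamma)\neq B_l(\gamma)$.

We claim that there are at most $|E|$ mergers. Given a merger
$(\gamma,l)$, pick $\beta\in B_{l+1}(\gamma)\setminus B_l(\gamma)$ and
set $\eta=r_l(\beta)$. Since $r_l(\gamma)=\gamma$ and
$\beta\notin B_l(\gamma)$, we have $\eta\neq\gamma$. On the other hand,
$r_{l+1}(\eta)=r_{l+1}(\beta)=\gamma$. Hence
$\eta\in R_l\setminus R_{l+1}$. The sets $R_l$ decrease, so $\eta$
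determines $l$, and then it determines $\gamma=r_{l+1}(\eta)$. The
assignment $(\gamma,l)\mapsto\eta\in E$ is therefore injective, which
proves the claim.

Now suppose that $\alpha$ is $k$-stagnant and let $\gamma=r_k(\alpha)$.
Since $\gamma\in B_k(\alpha)$, we have $B_l(\gamma)=B_l(\alpha)$ for
all $l\geq k$. If $l$ is as in Definition \ref{dF}(2), then
$\gamma=r_{l+1}(\alpha)\in R_{l+1}$, and so $(\gamma,l)$ is a merger.
Thus $\gamma$ is the first coordinate of at least $N_k$ mergers. By the
claim, there are at most $|E|/N_k$ such ordinals $\gamma$. As $E$ is
thin, each of them is the $k$-root of at most $M_k$ points. So at most
$M_k|E|/N_k$ points are $k$-stagnant. Summing over $k$ and using
(\ref{e1}) completes the proof.
\end{proof}

The last lemma gives compactness. Different finite subsets of a
homogeneous set may have unrelated witnesses. However, in all of them
the $k$-root of a point $\alpha$ lies in the same finite set
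$D_k(\alpha)$.

\begin{lem}\label{lcompact}
There is no infinite $A\subseteq\omega_1$ with
$[A]^{<\omega}\subseteq\fff_\ee$.
\end{lem}
\begin{proof}
Suppose that $A$ is such a set, and let $\alpha=\min A$. We choose
integers $0=j_0<j_1<\dots$ and finite sets $A_i\subseteq A$ as follows.
Given $j_i$, let $A_i$ be any subset of $A$ with $M_{j_i}+1$ points.
Then use (D2) to find $j_{i+1}>j_i$ such that
$\alpha\in D_{j_{i+1}}(\beta)$ for all $\beta\in A_i$. Next define,
recursively,
\[ i_0=0,\qquad k_n=j_{i_n},\qquad i_{n+1}=i_n+N_{k_n}. \]

Fix $m\geq1$. The set $\{\alpha\}\cup\bigcup_{i<i_m}A_i$ belongs to
$\fff_\ee$. Let $E$ be a witness for it, and compute roots and blocks
in $E$. For $i<i_m$, Lemma \ref{lroot}(1) gives
$A_i\subseteq B_{j_{i+1}}(\alpha)$, while thinness gives
$|B_{j_i}(\alpha)|\leq M_{j_i}<|A_i|$. So there is an $l$ with
$j_i\leq l<j_{i+1}$ and $B_{l+1}(\alpha)\neq B_l(\alpha)$.
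Consequently, for each $n<m$ there are at least $N_{k_n}$ integers $l$
with
\[ k_n\leq l<k_{n+1}\quad\text{and}\quad B_{l+1}(\alpha)\neq B_l(\alpha). \]
If $r_{k_{n+1}}(\alpha)=r_{k_n}(\alpha)$, then by monotonicity all
these $l$ satisfy $r_{l+1}(\alpha)=r_{k_n}(\alpha)$, and $\alpha$ is
$k_n$-stagnant in $E$. But $\alpha$ is mobile in $E$. Hence
\[ r_{k_0}(\alpha)>r_{k_1}(\alpha)>\dots>r_{k_m}(\alpha). \]

Consider the tree of all finite sequences $\gamma_0>\dots>\gamma_m$
with $\gamma_n\in D_{k_n}(\alpha)$ for every $n\leq m$. Its definition
involves no witness, and it is finitely branching by (D1). We have just
shown that it contains arbitrarily long sequences. By K\"onig's lemma
it has an infinite branch. This is an infinite decreasing sequence of
ordinals, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
A witness for $G$ is a witness for every subset of $G$, so $\fff_\ee$
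is hereditary. It is compact by Lemma \ref{lcompact}. Given a finite
$F\subseteq\omega_1$, let $E\subseteq F$ be as in Lemma \ref{lthin},
and let $G$ be the set of points which are mobile in $E$. Then
$G\in\fff_\ee$, and Lemma \ref{lmobile} gives
$|G|\geq(1-\delta/2)^2|F|\geq\ee|F|$.
\end{proof}

\noindent \textbf{Consequences.} A Bernstein set gives a filling family
over $\ccc$ with no perfect homogeneous set (see \cite{DK}), but that
family has homogeneous sets of size $\mathfrak c$. Transferring
$\fff_\ee$ along a bijection, we obtain a much stronger failure under CH.

\begin{cor}\label{cCH}
Assume CH. Then for every $0<\ee<1$ there is a compact $\ee$-filling
family over $\ccc$.
\end{cor}

In view of \cite{F}, Corollary 6D, the existence of a compact
$1/2$-filling family over $\mathfrak c$ is therefore independent of
ZFC, relative to the large cardinal hypothesis used there.

\begin{rem}\label{rlocal}
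Let $E$ be a witness for $G$, let $\beta$ be an ordinal with
$G\subseteq\beta$, and put $E'=E\cap\beta$. For $\alpha\in E'$ we have
$r^{E'}_k(\alpha)=r^E_k(\alpha)$ and
$B^{E'}_k(\alpha)=B^E_k(\alpha)\cap E'$. It follows that $E'$ is also a
witness for $G$. Thus $\fff_\ee\cap[\beta]^{<\omega}$ can be computed
from the sets $D_k(\alpha)$ with $\alpha<\beta$.
\end{rem}

\begin{rem}
Properties (D1) and (D2) force every initial segment to be countable,
so the construction does not apply to $\omega_2$. We do not know
whether there is a compact $1/2$-filling family over $\omega_2$.
\end{rem}

%--------------------------Definable-----------------------%

\section{Marczewski measurable $\ee$-filling families}

We turn to Theorem B. Given a map $\Phi:\ccc\to\ccc$, a set
$S\subseteq\{0,1\}^n$ and a point $z\in\ccc$, write
\[ \Phi(S,z)=\{\Phi(s\con z):s\in S\}. \]
The first lemma plays the role of the deciding trees of \cite{DK}. It
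decides only the sets whose points share a common tail $z$, and this is
why one-dimensional regularity suffices. Its proof is a fusion of the
type used in Glimm--Effros constructions.

\begin{lem}\label{lfusion}
Let $\fff\subseteq[\ccc]^{<\omega}$ be Marczewski measurable and let
$P\subseteq\ccc$ be perfect. Then there is a continuous injection
$\Phi:\ccc\to P$ such that, for every $n\in\omega$ and
$S\subseteq\{0,1\}^n$, the truth value of ``$\Phi(S,z)\in\fff$'' does
not depend on $z$.
\end{lem}
\begin{proof}
We construct continuous injections $\Phi_n:\ccc\to P$, starting from an
arbitrary one, $\Phi_0$. Suppose that $\Phi_n$ is given. For each
nonempty $S\subseteq\{0,1\}^n$, the map $z\mapsto\Phi_n(S,z)$ is a
continuous injection of $\ccc$ into $[\ccc]^{|S|}$. Applying Marczewski
measurability once for each $S$, we find a perfect $Z\subseteq\ccc$ on
which every statement ``$\Phi_n(S,z)\in\fff$'' has a constant truth
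value. Shrinking $Z$, we may also assume that
$\{\Phi_n(s\con z):z\in Z\}$ has diameter at most $2^{-n}$ for every
$s\in\{0,1\}^n$. Let $\psi_n:\ccc\to Z$ be a homeomorphism and put
\[ \Phi_{n+1}(s\con z)=\Phi_n\big(s\con\psi_n(z)\big)
\qquad (s\in\{0,1\}^n,\ z\in\ccc). \]
This is again a continuous injection into $P$.

For each $n$ consider the compact set of tuples
\[ K_n=\Big\{\big(\Phi_{n+1}(s\con z)\big)_{s\in\{0,1\}^n}:z\in\ccc\Big\}. \]
We claim that
\begin{equation}\label{e2}
\big(\Phi_m(s\con z)\big)_{s\in\{0,1\}^n}\in K_n
\qquad\text{for all } m>n \text{ and } z\in\ccc.
\end{equation}
This is clear for $m=n+1$. For the inductive step, write $z=t\con w$
with $t\in\{0,1\}^{m-n}$. Then
$\Phi_{m+1}(s\con z)=\Phi_m(s\con t\con\psi_m(w))$, and the tail
$t\con\psi_m(w)$ does not depend on $s$.

By (\ref{e2}) we have $\Phi_m[\ccc_s]\subseteq\Phi_{n+1}[\ccc_s]$ for
$m>n$ and $s\in\{0,1\}^n$, and the last set has diameter at most
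$2^{-n}$. So $(\Phi_m)$ converges uniformly to a continuous map
$\Phi:\ccc\to P$. As $K_n$ is closed, (\ref{e2}) also holds with $\Phi$
in place of $\Phi_m$. In particular $\Phi$ maps the sets $\ccc_s$,
$s\in\{0,1\}^n$, into the pairwise disjoint sets $\Phi_{n+1}[\ccc_s]$.
Hence $\Phi$ is injective. Finally, for each $z\in\ccc$ there is
$z'\in\ccc$ with $\Phi(S,z)=\Phi_{n+1}(S,z')=\Phi_n(S,\psi_n(z'))$ for
all $S\subseteq\{0,1\}^n$. The choice of $Z$ at stage $n$ completes the
proof.
\end{proof}

The second lemma is purely combinatorial. For
$S\subseteq\{0,1\}^{n+1}$ and $i\in\{0,1\}$, let
$S^i=\{s\in\{0,1\}^n:s\con i\in S\}$.

\begin{lem}\label{lrich}
Let $\ee>0$, and for each $n\in\omega$ let $\sss_n$ be a hereditary
family of subsets of $\{0,1\}^n$. Assume that
\begin{enumerate}
\item[(a)] each $\sss_n$ has a member of size at least $\ee2^n$, and
\item[(b)] $S^0,S^1\in\sss_n$ whenever $S\in\sss_{n+1}$.
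\end{enumerate}
Then there are $S_n\in\sss_n$ and $z_n\in\ccc$ such that the sets
$H_n=\{s\con z_n:s\in S_n\}$ increase, and their union is nonempty and
has no isolated points.
\end{lem}
\begin{proof}
Fix $c\in\omega$ with $2^{2-c}\leq\ee$. For $j\in\omega$ with
$2j+c\leq n$, a \textit{$j$-cell} of $\{0,1\}^n$ is a set of the form
\[ \{u\con v\con w:v\in\{0,1\}^{j+c}\},\quad\text{where }
u\in\{0,1\}^j \text{ and } w\in\{0,1\}^{n-2j-c}. \]
The $j$-cells partition $\{0,1\}^n$ into $2^{n-j-c}$ pieces. So the
total number of cells is at most $2^{n-c+1}\leq\ee2^{n-1}$. Call
$S\in\sss_n$ \textit{rich} if $|S|\geq\ee2^{n-1}$ and no cell meets $S$
in exactly one point.

Every $\sss_n$ has a rich member. Indeed, start with a set given by
(a). As long as some cell meets the current set in exactly one point,
delete that point. A cell used in this way misses all later sets, so it
is never used again. Hence at most $\ee2^{n-1}$ points are deleted, and
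the final set is rich.

If $S\in\sss_{n+1}$ is rich, then so is the larger of $S^0$ and $S^1$.
This follows from (b) and the fact that appending a fixed digit to all
elements of a cell produces a cell. By K\"onig's lemma there are rich
sets $S_n\in\sss_n$ and a point $y\in\ccc$ with $S_n=(S_{n+1})^{y(n)}$
for all $n$. Put $z_n=(y(n),y(n+1),\dots)$. Then
$\varnothing\neq H_n\subseteq H_{n+1}$.

Let $x\in\bigcup_nH_n$ and $j\in\omega$. Choose $n\geq2j+c$ and
$s\in S_n$ with $x=s\con z_n$. The $j$-cell of $s$ contains a second
point $s'\in S_n$. Then $s'\con z_n\in H_n$ is different from $x$ and
agrees with $x$ on the first $j$ coordinates. So $x$ is not isolated.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\Phi$ be given by Lemma \ref{lfusion}. Let $\sss_n$ consist of
those $S\subseteq\{0,1\}^n$ for which $\Phi(S,z)\in\fff$ for some,
equivalently all, $z\in\ccc$. This family is hereditary. Condition (a)
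of Lemma \ref{lrich} holds because $\fff$ is $\ee$-filling and $\Phi$
is injective. Condition (b) holds because
$\Phi(S^i,i\con z)\subseteq\Phi(S,z)$. Let $(H_n)$ be given by Lemma
\ref{lrich} and put $A=\bigcup_n\Phi[H_n]\subseteq P$. Every finite
subset of $A$ lies in some $\Phi[H_n]=\Phi(S_n,z_n)\in\fff$, so $A$ is
homogeneous. Since $\Phi$ is a homeomorphic embedding, $A$ is nonempty
and has no isolated points.
\end{proof}

\noindent \textbf{Consequences.} We first check that Theorem B contains
Theorem A of \cite{DK}.

\begin{cor}[Dodos--Kanellopoulos]\label{cDK}
A $C$-measurable $\ee$-filling family $\fff$ over $\ccc$ has a perfect
homogeneous set inside every perfect set $P$.
\end{cor}
\begin{proof}
For each $k\geq1$, the set $\fff\cap[P]^k$ differs from a closed subset
of $[P]^k$ by a meager one. By Mycielski's theorem there is a perfect
$P'\subseteq P$ such that $\fff\cap[P']^k$ is closed in $[P']^k$ for
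all $k$. Let $A\subseteq P'$ be given by Theorem B. Its closure $Q$ is
perfect, and $[A]^k$ is dense in $[Q]^k$ for every $k$. Hence $Q$ is
homogeneous.
\end{proof}

Next we combine the two main theorems.

\begin{proof}[Proof of Theorem C]
(1)$\Rightarrow$(2). By Theorem B, it suffices to show that every
$\Sig$ set $S\subseteq[\ccc]^{<\omega}$ is Marczewski measurable. That
this follows from (1) is due to J. Brendle and B. L\"owe \cite{BL}, and
we recall the argument. Let $h:\ccc\to[\ccc]^{<\omega}$ be a continuous
injection, and choose $a$ such that $h^{-1}(S)$ is $\Sigma^1_2(a)$. If
$h^{-1}(S)\not\subseteq L[a]$, then it has a perfect subset by the
Mansfield--Solovay theorem. Otherwise, pick $b\in\ccc\setminus L[a]$.
The perfect set $\{z: z(2n)=b(n)\text{ for all } n\}$ misses $L[a]$,
and so it misses $h^{-1}(S)$.

(2)$\Rightarrow$(3) is immediate.

(3)$\Rightarrow$(1). Suppose that $\ccc\subseteq L[a]$, and let
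$0<\ee<1$ be arbitrary. The set $\mathrm{HC}$ of hereditarily countable
sets is then equal to $L_{\omega_1}[a]$. We use two standard facts
(\cite{J}, Chapters 13 and 25). First, the function sending
$x\in\mathrm{HC}$ to its set of predecessors in the canonical
well-ordering $<_a$ of $L[a]$ is $\Sigma_1$ over $\mathrm{HC}$ in the
parameter $a$. Second, a set of reals which is $\Sigma_1$ over
$\mathrm{HC}$ in $a$ is $\Sigma^1_2(a)$.

Let $(x_\alpha)_{\alpha<\omega_1}$ be the $<_a$-increasing enumeration
of $\ccc$. In the proof of Lemma \ref{lD}, always take the $<_a$-least
suitable sequence $(\beta_n)$ and the least suitable integers $k_n$. By
the first fact and $\Sigma_1$-recursion, the function
\[ \omega_1\ni\beta\longmapsto
W_\beta=\big\langle\big(x_\alpha,(D_k(\alpha))_{k\in\omega}\big):
\alpha<\beta\big\rangle \]
is $\Sigma_1$ over $\mathrm{HC}$ in $a$. By Theorem \ref{tA}, the family
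\[ \fff=\big\{\{x_\alpha:\alpha\in G\}:G\in\fff_\ee\big\} \]
is compact and $\ee$-filling over $\ccc$.

Let $F\subseteq\ccc$ be finite, and let $\beta$ be any countable
ordinal with $F\subseteq\{x_\alpha:\alpha<\beta\}$. By Remark
\ref{rlocal}, we have $F\in\fff$ if and only if some
$E\in[\beta]^{<\omega}$ is a witness for
$\{\alpha<\beta:x_\alpha\in F\}$. This is a bounded statement about
$F$, $W_\beta$, $[\beta]^{<\omega}$ and the recursive sequences $(M_k)$
and $(N_k)$. Hence both $\fff$ and its complement are $\Sigma_1$ over
$\mathrm{HC}$ in $a$. So $\fff$ is $\Delta^1_2(a)$, and (3) fails.
\end{proof}

Since $|\ccc\cap L[a]|\leq\aleph_1$ for every real $a$, the conditions
of Theorem C hold whenever CH fails. They fail if $V=L$. We do not know
whether they imply the existence of \textit{perfect} homogeneous sets
for $\Sig$ filling families. For Marczewski measurable families in
general, such sets need not exist.

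\begin{examp}\label{ex}
There is a Marczewski measurable $1/2$-filling family over $\ccc$ with
no perfect homogeneous set.

Call a perfect set $K\subseteq[\ccc]^2$ \textit{simple} if its members
either have a common point or are pairwise disjoint. Every perfect
subset of $[\ccc]^2$ has a simple perfect subset: shrink it until the
maps $\min$ and $\max$ have disjoint ranges and each of them is
constant or injective. Enumerate the simple sets as
$(K_\xi)_{\xi<\mathfrak c}$ and the perfect subsets of $\ccc$ as
$(P_\xi)_{\xi<\mathfrak c}$.

We choose pairwise disjoint pairs
$e_\xi=\{x_\xi,y_\xi\}\subseteq P_\xi$ with $e_\xi\notin K_\eta$ for
all $\eta\leq\xi$. At stage $\xi$, take $x_\xi\in P_\xi$ outside the
earlier pairs and different from the common point of each $K_\eta$,
$\eta\leq\xi$, that has one. Each of these $K_\eta$ has at most one
member containing $x_\xi$, so fewer than $\mathfrak c$ values of
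$y_\xi$ are forbidden. Let $\mathcal E=\{e_\xi:\xi<\mathfrak c\}$. Each
$K_\eta$ meets $\mathcal E$ in fewer than $\mathfrak c$ points and
splits into $\mathfrak c$ disjoint perfect sets. Therefore every
perfect subset of $[\ccc]^2$ has a perfect subset missing $\mathcal E$.

Let $\fff$ consist of the finite sets which include no $e_\xi$. It is
$1/2$-filling because the $e_\xi$ are pairwise disjoint, and no $P_\xi$
is homogeneous. Given a perfect $K\subseteq[\ccc]^k$, shrink it until
each of the finitely many projections to a pair of coordinates is
either constant, or injective with range missing $\mathcal E$. The
resulting perfect set is included in $\fff$ or disjoint from $\fff$. So
$\fff$ is Marczewski measurable.
\end{examp}

%--------------------------Banach spaces-----------------------%

\section{Connections with Banach spaces}

A sequence in a Banach space is \textit{Ces\`aro summable} if its
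arithmetic means converge in norm. The link between this notion and
filling families is well known (see \cite{F} and Section 5 of
\cite{DK}). Through it, Theorem A gives an uncountable version of
Schreier's weakly null sequence with no Ces\`aro summable subsequence.

\begin{prop}\label{pB}
For every $0<\ee<1$ there are a Banach space $X$ and unit vectors
$(e_\alpha)_{\alpha<\omega_1}$ in $X$ with the following properties.
\begin{enumerate}
\item[(1)] For every sequence $(\alpha_n)$ of distinct countable
ordinals, $(e_{\alpha_n})$ is weakly null.
\item[(2)] $\big\|\sum_{\alpha\in F}\pm e_\alpha\big\|\geq\ee|F|$ for
every finite $F\subseteq\omega_1$ and every choice of signs.
\end{enumerate}
In particular, $\{e_\alpha:\alpha<\omega_1\}\cup\{0\}$ is an
uncountable weakly compact set which contains no Ces\`aro summable
sequence of distinct vectors.
\end{prop}
\begin{proof}
Let $X$ be the completion of $c_{00}(\omega_1)$ under the norm
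\[ \|x\|=\sup\Big\{\sum_{\alpha\in G}|x(\alpha)|:G\in\fff_\ee\Big\}, \]
and let $(e_\alpha)$ be the unit vector basis. Since $\fff_\ee$ is
$\ee$-filling, it contains all singletons and (2) holds.

View $\fff_\ee$ as a compact subset of $\{0,1\}^{\omega_1}$. For
$x\in c_{00}(\omega_1)$ define $Tx\in C(\fff_\ee)$ by
$Tx(G)=\sum_{\alpha\in G}x(\alpha)$. As $\fff_\ee$ is hereditary, we
have $\|Tx\|_\infty\leq\|x\|\leq2\|Tx\|_\infty$. So $T$ extends to an
isomorphic embedding of $X$ into $C(\fff_\ee)$. If the $\alpha_n$ are
distinct, then $(Te_{\alpha_n})$ is bounded and tends to $0$ pointwise,
because every $G\in\fff_\ee$ is finite. The dominated convergence
theorem now gives (1).

Weak compactness follows from (1) and the Eberlein--\v{S}mulian
theorem. By (1), the means of a sequence of distinct vectors from the
set can only converge to $0$, and (2) rules this out.
\end{proof}

\begin{rem}
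If $\fff$ is a compact, hereditary, $C$-measurable family over $\ccc$
containing the singletons, and its density function tends to infinity,
then the associated space has a Ces\`aro summable sequence of distinct
basis vectors (\cite{DK}, Section 5). By Corollary \ref{cCH} and the
proof above, under CH the measurability assumption cannot be removed
from that result.
\end{rem}

%--------------------------Bibliography-----------------------%

\begin{thebibliography}{99}

\bibitem[AD]{AD} A. W. Apter and M. D\v{z}amonja, \textit{Some remarks
on a question of D. H. Fremlin regarding $\ee$-density}, Arch. Math.
Logic 40 (2001), 531--540.

\bibitem[AM]{AM} S. A. Argyros and P. Motakis, \textit{$\alpha$-large
families and applications to Banach space theory}, arXiv:1302.0715.

\bibitem[APR]{APR} A. Avil\'es, G. Plebanek and J. Rodr\'iguez,
\textit{The McShane integral in weakly compactly generated spaces},
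J. Funct. Anal. 259 (2010), 2776--2792.

\bibitem[BLT]{BLT} C. Brech, J. Lopez-Abad and S. Todor\v{c}evi\'{c},
\textit{Homogeneous families on trees and subsymmetric basic
sequences}, arXiv:1607.06135.

\bibitem[BL]{BL} J. Brendle and B. L\"owe, \textit{Solovay-type
characterizations for forcing-algebras}, J. Symbolic Logic 64 (1999),
1307--1323.

\bibitem[DK]{DK} P. Dodos and V. Kanellopoulos, \textit{On filling
families of finite subsets of the Cantor set}, arXiv:0805.2031.

\bibitem[D]{D} M. D\v{z}amonja, \textit{Ramsey methods and the problem
DU}, CRM Barcelona Publications 7 (2011), 1--12.

\bibitem[DP]{DP} M. D\v{z}amonja and G. Plebanek,
\textit{Generalisations of $\ee$-density}, Acta Univ. Carolin. Math.
Phys. 44 (2003), no. 2, 57--64.

\bibitem[F]{F} D. H. Fremlin, \textit{Problem DU}, research note,
University of Essex. Numbered results are quoted from the version of
30 September 2009 or as cited in \cite{DK}.

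\bibitem[J]{J} T. Jech, \textit{Set Theory}, third millennium edition,
Springer, 2003.

\bibitem[K]{K} A. S. Kechris, \textit{Classical Descriptive Set
Theory}, Grad. Texts in Math. 156, Springer, 1995.

\bibitem[LT]{LT} J. Lopez-Abad and S. Todor\v{c}evi\'{c},
\textit{Positional graphs and conditional structure of weakly null
sequences}, Adv. Math. 242 (2013), 163--186.

\bibitem[T]{T} S. Todor\v{c}evi\'{c}, \textit{Partitioning pairs of
countable ordinals}, Acta Math. 159 (1987), 261--294.

\bibitem[V]{V} D. Velleman, \textit{$\omega$-morasses, and a weak form
of Martin's axiom provable in ZFC}, Trans. Amer. Math. Soc. 285 (1984),
617--627.

\end{thebibliography}

\end{document}
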